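\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\pd}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\numberwithin{equation}{section}
\title{Reflections, contractions and the sharp Hausdorff--Young inequality on Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The best constant in the Hausdorff--Young inequality is determined, for all exponents, on every connected amenable unimodular Lie group $G$. It is the Babenko--Beckner constant of dimension $\dim G/K$, where $K$ is a maximal compact subgroup. This covers the Heisenberg groups and the Weyl transform, for which Klein and Russo had found the constant when the dual exponent is an even integer. It is also proved that the local constant of an arbitrary unimodular Lie group is the Euclidean one. The proofs rest on writing the squared modulus of an operator as the square of a supercharge that anticommutes with a reflection, and on contractions of the group. An application to the Dunkl transform is obtained from the addition rule of $sl_{-1}(2)$.
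\end{abstract}

\section{Introduction}
The Hausdorff--Young inequality is one of the basic estimates of Fourier analysis. Throughout this paper $1<p<2$ and $1/p+1/q=1$. For $\widehat f(\xi)=\int f(x)e^{-2\pi i x\cdot \xi}\,dx$ on $\RR^n$, the inequality has the sharp form
\begin{align}
\label{Beckner}
\|\widehat f\|_q\le B_p^{\,n}\|f\|_p,\qquad B_p=\left(p^{1/p}/q^{1/q}\right)^{1/2},
\end{align}
with equality for real Gaussians. This is due to Babenko \cite{Babenko} when $q$ is an even integer and to Beckner \cite{Beckner} in general.

The same question can be posed on a unimodular Lie group $G$. The Fourier transform of $f$ is then the operator $\lambda(f)=\int f(g)\lambda(g)\,dg$, where $\lambda$ is the left regular representation. The von Neumann algebra $VN(G)$ generated by $\lambda$ carries the Plancherel trace $\tau$, for which $\tau(\lambda(f)^*\lambda(f))=\|f\|_2^2$, and one sets $\|X\|_q=(\tau|X|^q)^{1/q}$. When $G$ is of type I, $\|\lambda(f)\|_q^q$ is the integral of $\mathrm{Tr}\,|\pi(f)|^q$ over the irreducible representations $\pi$ against the Plancherel measure. Kunze \cite{Kunze} showed that
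\begin{align}
\label{Kunze}
\|\lambda(f)\|_q\le \|f\|_p .
\end{align}
Let $H_p(G;U)$ be the best constant in this inequality for functions supported in an open set $U$. The global constant is $H_p(G)=H_p(G;G)$. The local constant $H_p^{\mathrm{loc}}(G)$ is the infimum of $H_p(G;U)$ over the neighborhoods $U$ of the identity. Neither depends on the normalization of the Haar measure.

The study of $H_p(G)$ goes back to Russo \cite{Russo}. In 1978, Klein and Russo \cite{KR} proved that the Heisenberg group $\mathbb{H}_d$, of dimension $2d+1$, has $H_p(\mathbb H_d)=B_p^{2d+1}$ when $q$ is an even integer. Their argument goes through Young's convolution inequality and does not apply to the other exponents, for which the problem has, to our knowledge, stayed open. For a simply connected nilpotent group whose generic coadjoint orbits have dimension $2d$, one has $H_p(G)\le B_p^{\dim G-d}$ for all $p$ \cite{BSL}; on $\mathbb H_d$ this only gives $B_p^{d+1}$.

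The local constant of the $n$-torus is $B_p^n$ \cite{Kamaly,Sjolin}. Cowling, Martini, M\"uller and Parcet \cite{CMMP} proved that $H_p^{\mathrm{loc}}(G)\ge B_p^{\dim G}$ for every Lie group. They obtained the matching upper bound for central functions on compact connected groups, as well as partial results on $\mathbb H_d$, and left open whether the lower bound is always an equality.

Our approach has parallels with two devices that Genest, Vinet and Zhedanov \cite{GVZ} applied to a superintegrable system on the sphere. The first is the use of reflections. Operators are added according to the rule of the algebra $sl_{-1}(2)$,
\begin{align}
\label{Coproduct}
A^{(1)}R^{(2)}+A^{(2)},\qquad \{A^{(2)},R^{(2)}\}=0,
\end{align}
in which one term is multiplied by a reflection, and the Hamiltonian becomes, up to a constant, the square of a first-order supercharge. The second is the contraction to a Euclidean model. Here $X^*X$ will play the part of the Hamiltonian. Real and imaginary perturbations of $X$ become, respectively, a plain sum and a sum twisted by a reflection, and this allows their effects on $\|X\|_q$ to be compared. The comparison is what is needed to extend to operators the Gaussian flow by which Janson \cite{Janson} reproved \eqref{Beckner}. Contractions of the group then identify the constant.

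Two results will be established. First, \emph{if $G$ is a connected unimodular Lie group that is amenable (its quotient by its radical is compact) and if $K$ is a maximal compact subgroup, then for all $1<p<2$}
\begin{align}
\label{Global}
H_p(G)=B_p^{\,\dim G/K}.
\end{align}
In particular, $H_p(G)=B_p^{\dim G}$ for the Heisenberg groups and for all simply connected nilpotent groups. Second, \emph{if $G$ is any unimodular Lie group of dimension $n$ and $U_\delta$ is the ball of radius $\delta$ in exponential coordinates, then for all $1<p<2$ there is a constant $C$ such that, for $\delta$ small,}
\begin{align}
\label{Local}
B_p^{\,n}\le H_p(G;U_\delta)\le B_p^{\,n}+C\delta^{1/6}.
\end{align}
Hence $H_p^{\mathrm{loc}}(G)=B_p^{\dim G}$.

The remaining sections are arranged in the following way. Section 2 introduces the supercharge and compares the two second variations. In Section 3, this comparison is turned into an inequality that cuts a function into Gaussian pieces at no cost. Section 4 treats the contractions and gives the lower bounds. The upper bounds in \eqref{Global} and \eqref{Local} are proved in Sections 5 and 6. Section 7 deals with the Dunkl transform, and the questions that remain are listed in the conclusion.

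\section{The supercharge and the second variation of the norm}
This section is concerned with an arbitrary von Neumann algebra $\cM$ equipped with a normal semifinite faithful trace $\tau$ (see \cite{PX} for background). Let $\cA=\cM\cap L^2(\cM,\tau)$, with the norm $\|X\|_\infty+\|X\|_2$, and let
\begin{align*}
\cN(X)=\tau|X|^q,\qquad X\in\cA .
\end{align*}
Derivatives of $\cN$ are taken over the reals. At a given point $X$, we write $\cN'[Y]$ and $\cN''[Y,Y']$ for the first two differentials, and $\cN''[Y]=\cN''[Y,Y]$. It will be shown that \emph{$\cN$ is of class $C^2$ on $\cA$ and that at every point}
\begin{align}
\label{Key}
\cN''[iY]\le (q-1)\,\cN''[Y],\qquad Y\in\cA .
\end{align}
For scalars this is a familiar property of power functions \cite{CD}. Related noncommutative estimates occur in the study of diffusion semigroups \cite{Kriegler}.

\subsection{Plain and twisted sums}
In the algebra of $2\times2$ matrices over $\cM$, with the trace $\widetilde\tau=\mathrm{Tr}\otimes\tau$, put
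\begin{align*}
Q_X=\begin{pmatrix}0&X\\X^*&0\end{pmatrix},\qquad R=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\end{align*}
This self-adjoint dilation is a standard tool for trace norms (see \cite{BCL}). One has $\{Q_X,R\}=0$ and $Q_X^2=XX^*\oplus X^*X$, so that
\begin{align*}
2\cN(X)=\widetilde\tau\,F(Q_X),\qquad F(t)=|t|^q .
\end{align*}
For real $t$, the two perturbations to be compared read
\begin{align}
\label{Sums}
Q_{X+tY}=Q_X+t\,Q_Y,\qquad Q_{X+itY}=Q_X+it\,R\,Q_Y .
\end{align}
In the second sum one term carries the reflection, as in \eqref{Coproduct}.

\subsection{The second variation}
Left and right multiplication by $Q_X$ are commuting bounded self-adjoint operators on $L^2(\widetilde\tau)$. Let $\nu_Y$ be their joint spectral measure at the vector $Q_Y$. If $E$ is the spectral resolution of $Q_X$, then
\begin{align*}
\nu_Y(I\times J)=\|E(I)\,Q_Y\,E(J)\|_2^2,
\end{align*}
and $\nu_Y$ has total mass $\|Q_Y\|_2^2$. For $m\ge2$, the second derivative of $\widetilde\tau\big((Q_X+tQ_Y)^m\big)$ at $t=0$ is $m\sum_{j=0}^{m-2}\widetilde\tau(Q_X^jQ_YQ_X^{m-2-j}Q_Y)$. Hence every real polynomial $P$ with $P(0)=P'(0)=0$ satisfies the Daletskii--Krein formula
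\begin{align}
\label{DK}
\frac{d^2}{dt^2}\Big|_{t=0}\widetilde\tau\,P(Q_{X+tY})=\iint\frac{P'(a)-P'(b)}{a-b}\,d\nu_Y(a,b).
\end{align}
Since $q>2$, the function $F''$ is continuous. Given $L>0$, choose such polynomials $P_j$ with $P_j''\to F''$ uniformly on $[-L,L]$. On that interval $|P_j(t)-F(t)|\le t^2\sup|P_j''-F''|$, so $\widetilde\tau P_j(Q_X)\to2\cN(X)$ uniformly on the ball of radius $L$ in $\cA$. By \eqref{DK}, the second differentials converge uniformly on this ball, and the first differentials vanish at the origin. It follows that $\cN$ is $C^2$, that its differentials are bounded on bounded sets, and that
\begin{align}
\label{Hessian}
2\cN''[Y]=\iint \kappa(a,b)\,d\nu_Y(a,b),\qquad \kappa(a,b)=\frac{F'(a)-F'(b)}{a-b},
\end{align}
with $\kappa(a,a)=F''(a)$.

\subsection{Effect of the reflection}
Because $R$ anticommutes with $Q_X$, one has $E(I)R=RE(-I)$. In view of \eqref{Sums}, this gives $\nu_{iY}(I\times J)=\nu_Y((-I)\times J)$. The inequality \eqref{Key} is thus reduced to
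\begin{align}
\label{Scalar}
\kappa(-a,b)\le(q-1)\,\kappa(a,b),\qquad a,b\in\RR .
\end{align}
For $a,b>0$ with $a/b=e^{2\theta}$, one finds
\begin{align*}
\frac{\kappa(a,b)}{\kappa(-a,b)}=\frac{a^{q-1}-b^{q-1}}{a^{q-1}+b^{q-1}}\cdot\frac{a+b}{a-b}=\frac{\tanh\big((q-1)\theta\big)}{\tanh\theta}.
\end{align*}
This ratio lies between $1$ and $q-1$, since $\tanh$ is increasing and concave on $[0,\infty)$. As $\kappa$ is nonnegative, continuous and invariant under $(a,b)\mapsto(-a,-b)$, the inequality \eqref{Scalar} holds for all signs, and \eqref{Key} is proved.

Since $(p-1)(q-1)=1$, the result says that the symmetric bilinear form
\begin{align*}
\mathcal S[Y,Y']=\cN''[Y,Y']-(p-1)\,\cN''[iY,iY']
\end{align*}
is positive semidefinite. Its values on the base point $X$ can be computed. Homogeneity gives $\cN'[X]=q\cN$ and $\cN''[X,Y]=(q-1)\cN'[Y]$. Phase invariance gives $\cN'[iX]=0$ at every $X$, and differentiating this identity in the direction $iY$ yields $\cN''[iX,iY]=\cN'[Y]$. Therefore $\mathcal S[X,Y]=(q-p)\cN'[Y]$. Expanding $\mathcal S[Y-cX,Y-cX]\ge0$, one obtains
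\begin{align}
\label{Key-2}
\mathcal S[Y,Y]\ge(q-p)\left(2c\,\cN'[Y]-qc^2\cN\right),\qquad c\in\RR .
\end{align}

\section{Gaussian localization}
The inequality \eqref{Key-2} will now be integrated along Janson's flow \cite{Janson} (see also \cite{IV}).

\subsection{The inequality}
For $\eta>0$, let $g_\eta$ be the Gaussian on $\RR^n$ given by
\begin{align*}
g_\eta(x)=\Big(\frac{p}{2\pi\eta^2}\Big)^{n/(2p)}e^{-|x|^2/(2\eta^2)},\qquad \|g_\eta\|_p=1,\qquad \|\widehat{g_\eta}\|_q=B_p^{\,n}.
\end{align*}
\emph{Let $\Omega$ be a compact space, let $x:\Omega\to\RR^n$ be continuous and let $\Lambda:C(\Omega)\to\cA$ be a bounded complex-linear map. If $y$ is a centered Gaussian vector in $\RR^n$ with covariance $(q\eta^2)^{-1}I$, then}
\begin{align}
\label{Localization}
\Big(\EE\,\|\Lambda(e^{iy\cdot x})\|_q^q\Big)^{1/q}\le\Big(\int_{\RR^n}\|\Lambda(g_\eta(x-a))\|_q^p\,da\Big)^{1/p}.
\end{align}
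On a group, this will be used with $\Lambda(m)=\lambda(mf)$, where $f\in C_c(G)$ and $\Omega$ is the support of $f$.

\subsection{The flow}
Let $T=1/(p\eta^2)$. For $w=u+iv\in\mathbb C^n$ and $0\le t\le T$, define
\begin{align*}
Z(w,t)=\Lambda\big(e^{w\cdot x-pt|x|^2/2}\big),\qquad V(u,v,t)=\cN(Z(w,t)).
\end{align*}
The function $Z$ is smooth with values in $\cA$ and holomorphic in $w$. With subscripts denoting derivatives in $w_j$, it satisfies $2\pd_tZ=-p\sum_jZ_{jj}$. By Section 2 and the homogeneity of $\cN$, the function $V$ is $C^2$ and its derivatives of order at most two are bounded by $Ce^{C|u|}$, uniformly in $v$ and $t$. This justifies the differentiations under Gaussian integrals made below. The chain rule gives
\begin{align*}
\pd_{u_j}V&=\cN'[Z_j], & 2\pd_tV&=-p\sum_j\cN'[Z_{jj}],\\
\pd_{u_j}^2V&=\cN'[Z_{jj}]+\cN''[Z_j], & \pd_{v_j}^2V&=-\cN'[Z_{jj}]+\cN''[iZ_j].
\end{align*}
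The terms containing $Z_{jj}$ cancel in the following combination, and \eqref{Key-2} shows that for every $c\in\RR^n$
\begin{align}
\label{Pointwise}
\big(2\pd_t+\Delta_u-(p-1)\Delta_v\big)V=\sum_j\mathcal S[Z_j,Z_j]\ge(q-p)\big(2c\cdot\nabla_uV-q|c|^2V\big).
\end{align}
Let $\gamma$ be a standard Gaussian vector in $\RR^n$, let $\epsilon>0$ and set
\begin{align*}
\Phi(u,t)=\epsilon+\EE\,V\big(u,\sqrt{(p-1)(T-t)}\,\gamma,t\big).
\end{align*}
Averaging \eqref{Pointwise} over $v$ gives $(2\pd_t+\Delta)\Phi\ge(q-p)(2c\cdot\nabla\Phi-q|c|^2\Phi)$. With the choice $c=\nabla\Phi/(q\Phi)$, this becomes
\begin{align*}
(2\pd_t+\Delta)\Phi\ge\Big(1-\frac pq\Big)\frac{|\nabla\Phi|^2}{\Phi},\qquad\text{that is,}\qquad(2\pd_t+\Delta)\Phi^{p/q}\ge0 .
\end{align*}
Consequently $t\mapsto\EE\,\Phi(\sqrt t\,\gamma,t)^{p/q}$ is nondecreasing. Compare $t=0$ with $t=T$ and let $\epsilon\to0$. Since $(p-1)T=1/(q\eta^2)$, one obtains
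\begin{align*}
\Big(\EE\,\|\Lambda(e^{iy\cdot x})\|_q^q\Big)^{p/q}\le\int_{\RR^n}\big\|\Lambda\big(e^{u\cdot x-|x|^2/(2\eta^2)}\big)\big\|_q^p\;\frac{e^{-|u|^2/(2T)}}{(2\pi T)^{n/2}}\,du .
\end{align*}
Under the substitution $u=a/\eta^2$, the Gaussian measure on the right becomes $g_\eta(a)^p\,da$. Moving the factor $g_\eta(a)$ inside the norm gives \eqref{Localization}.

\section{Contractions}
When $\eta$ is small, the functions on the right of \eqref{Localization} are concentrated and only see a contraction of the group. The two limits that will be needed are computed in this section.

\subsection{Moments}
For $f\in C_c(G)$ and $m\ge1$, one has
\begin{align}
\label{Moments}
\tau|\lambda(f)|^{2m}=\int_{G^{2m-1}}\overline{f(g_1)}f(g_2)\cdots\overline{f(g_{2m-1})}f(g_{2m})\,dg_1\cdots dg_{2m-1},
\end{align}
where $g_{2m}=g_{2m-1}g_{2m-2}^{-1}\cdots g_2^{-1}g_1$. These moments control the $q$-norm in the following sense. Let $X_\eta$ be operators whose operator norms are bounded uniformly, let $c_\eta>0$, and let $X_0$ be a bounded square-integrable operator in another algebra with trace $\tau_0$. Then
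\begin{align}
\label{Weierstrass}
c_\eta\,\tau|X_\eta|^{2m}\to\tau_0|X_0|^{2m}\ \text{ for all } m\ge1\qquad\Longrightarrow\qquad c_\eta\,\tau|X_\eta|^q\to\tau_0|X_0|^q .
\end{align}
To see this, write $s^{q/2}=s\cdot s^{q/2-1}$ and approximate the second factor uniformly by polynomials on a compact interval containing all the spectra. The error is controlled by the moment with $m=1$.

\subsection{Contraction to Euclidean space}
Let $K$ be a compact subgroup of $G$, possibly trivial. Let $\mathfrak p\cong\RR^d$ be an $\mathrm{Ad}\,K$-invariant complement of its Lie algebra, with an invariant inner product. Near $K$, group elements have the unique form $\exp(x)k$ with $x\in\mathfrak p$ small. The Haar measure is $J(x)\,dx\,dk$, where $dk$ is a probability measure, $J$ is smooth, and we normalize $J(0)=1$. For an $\mathrm{Ad}\,K$-invariant $\varphi\in C_c(\mathfrak p)$, let $\varphi_\eta(\exp(x)k)=\eta^{-d/p}\varphi(x/\eta)$. Then, as $\eta\to0$,
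\begin{align}
\label{Contraction-1}
\|\varphi_\eta\|_p\to\|\varphi\|_p,\qquad\|\lambda(\varphi_\eta)\|_q\to\|\widehat\varphi\|_q .
\end{align}
The first limit is immediate. For the second, take $X_\eta=\eta^{-d/q}\lambda(\varphi_\eta)$ and $c_\eta=\eta^d$. The operators $X_\eta$ are uniformly bounded because the functions $\eta^{-d}\varphi(x/\eta)$ are bounded in $L^1$. Put $g_j=\exp(\eta x_j)k_j$ in \eqref{Moments}. The $\mathfrak p$-coordinate of $g_{2m}$ is
\begin{align*}
\eta\sum_{j=1}^{2m-1}(-1)^{j-1}\mathrm{Ad}(k_j')\,x_j+O(\eta^2),
\end{align*}
where the $k_j'\in K$ depend only on $k_1,\ldots,k_{2m-1}$. By dominated convergence and the invariance of $\varphi$, the quantity $\eta^d\tau|X_\eta|^{2m}$ tends to $\int|\widehat\varphi|^{2m}$, and \eqref{Weierstrass} applies.

Letting $\varphi$ approach a radial Gaussian in $L^p$ yields the lower bounds in \eqref{Global} and \eqref{Local}. For trivial $K$, this is the lower bound of \cite{CMMP}.

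\subsection{Contraction to a direct product}
Suppose that $\chi:G\to\RR$ is a surjective Lie group homomorphism. Its kernel $N$ is a closed normal subgroup and is therefore unimodular. Choose a one-parameter subgroup $e_t$ with $\chi(e_t)=t$. Every element of $G$ has the unique form $e_tz$ with $z\in N$, and the Haar measure is $dt\,dz$. Write $(\varphi\otimes h)(e_tz)=\varphi(t)h(z)$ and $\varphi_\eta(t)=\eta^{-1/p}\varphi(t/\eta)$. For $\varphi\in L^p(\RR)$ and $h\in C_c(N)$, one has
\begin{align}
\label{Contraction-2}
\lim_{\eta\to0}\|\lambda(\varphi_\eta\otimes h)\|_q=\|\widehat\varphi\|_q\,\|\lambda_N(h)\|_q ,
\end{align}
where $\lambda_N$ is the regular representation of $N$. By \eqref{Kunze}, it is enough to treat $\varphi\in C_c(\RR)$. Take $X_\eta=\eta^{-1/q}\lambda(\varphi_\eta\otimes h)$ and $c_\eta=\eta$, and put $g_j=e_{\eta t_j}z_j$ in \eqref{Moments}. Then $g_{2m}=e_{\eta t}\,z(\eta)$, where $t=\sum_j(-1)^{j-1}t_j$ and $z(\eta)\to z_{2m-1}z_{2m-2}^{-1}\cdots z_1$. The rescaled moments thus converge to those of $\varphi\otimes h$ on the direct product $\RR\times N$, and \eqref{Weierstrass} gives \eqref{Contraction-2}.

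\section{The global constant}
The upper bound in \eqref{Global} is obtained by passing repeatedly to a normal subgroup. Each quotient isomorphic to $\RR$ will be seen to contribute a factor $B_p$.

\subsection{Quotient isomorphic to the real line}
Keep the notation of Section 4.3. Let $f\in C_c(G)$ and $f_a(z)=f(e_az)$. Since $\chi$ is a homomorphism, multiplying $f$ by $e^{iy\chi}$ leaves all the moments \eqref{Moments} unchanged, and hence also $\|\lambda(f)\|_q$. With $x=\chi$, the inequality \eqref{Localization} therefore reads
\begin{align}
\label{Slices}
\|\lambda(f)\|_q\le\Big(\int_\RR\|\lambda(f\,g_\eta(\chi-a))\|_q^p\,da\Big)^{1/p}.
\end{align}
A left translation of a function multiplies its Fourier transform by a unitary. The function on the right can thus be replaced by $e_tz\mapsto g_\eta(t)f_{a+t}(z)$. By \eqref{Kunze} and Minkowski's inequality, replacing it further by $g_\eta\otimes f_a$ changes the right-hand side by at most
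\begin{align*}
\Big(\iint g_\eta(t)^p\,\|f_{a+t}-f_a\|_p^p\,dt\,da\Big)^{1/p},
\end{align*}
which tends to $0$ with $\eta$. Now $\|\lambda(g_\eta\otimes f_a)\|_q\le\|f_a\|_p$, so \eqref{Contraction-2} and dominated convergence give
\begin{align}
\label{Step}
\|\lambda(f)\|_q\le B_p\Big(\int_\RR\|\lambda_N(f_a)\|_q^p\,da\Big)^{1/p},\qquad\text{whence}\qquad H_p(G)\le B_p\,H_p(N).
\end{align}
For even $q$, this kind of estimate for semidirect products is found in \cite{KR}.

\subsection{Compact quotient}
If $N$ is a closed normal subgroup and $G/N$ is compact, a standard interpolation argument shows that
\begin{align}
\label{Compact}
H_p(G)\le H_p(N).
\end{align}
Indeed, let $s:G/N\to G$ be a Borel section and regard $VN(N)$ as a subalgebra of $VN(G)$. The map $h\mapsto\int_{G/N}\lambda(s(b))h(b)\,db$ is a contraction from $L^1(G/N;VN(N))$ to $VN(G)$. By the Plancherel identity, it is an isometry from $L^2(G/N;L^2(VN(N)))$ to $L^2(VN(G))$. By complex interpolation \cite{PX}, it is a contraction from $L^p(G/N;L^q(VN(N)))$ to $L^q(VN(G))$. It sends $h(b)=\lambda_N(f(s(b)\,\cdot))$ to $\lambda(f)$, and \eqref{Compact} follows.

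\subsection{Induction}
For a connected Lie group, write $d(G)=\dim G/K$ with $K$ maximal compact. This is Iwasawa's characteristic index, and $d(G)=d(N)+d(G/N)$ for every closed connected normal subgroup $N$ \cite{Iwasawa}. We prove that $H_p(G)\le B_p^{d(G)}$ for $G$ connected, unimodular and amenable.

The radical of $G$ is closed, connected and normal, and it has compact quotient. By \eqref{Compact}, one may thus suppose that $G$ is solvable. We proceed by induction on $\dim G$, the case of the trivial group being clear. If $G$ is nontrivial, the closure of its commutator subgroup is a proper connected subgroup, and the quotient is a nontrivial product of lines and circles. Projecting on one factor produces a closed connected normal subgroup $N$ of codimension one, which is again solvable and unimodular. If $G/N$ is a line, then $d(G)=d(N)+1$ and \eqref{Step} applies. If it is a circle, then $d(G)=d(N)$ and \eqref{Compact} applies. Together with Section 4.2, this proves \eqref{Global}.

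\subsection{The Heisenberg group and the Weyl transform}
As $\mathbb H_d$ has no nontrivial compact subgroup, one gets $H_p(\mathbb H_d)=B_p^{2d+1}$ for all $p$. Consider next the Weyl transform
\begin{align*}
W(f)=\int_{\RR^{2d}}f(u,v)\,e^{u\cdot\pd_x+2\pi i\,v\cdot x}\,du\,dv ,
\end{align*}
which maps $L^2(\RR^{2d})$ unitarily onto the Hilbert--Schmidt operators on $L^2(\RR^d)$ \cite{Folland}. The reduced Heisenberg group $\RR^{2d}\times\RR/\mathbb Z$ has characteristic index $2d$. On this group, the function $f(u,v)e^{-2\pi it}$ has a single nonzero Fourier coefficient, namely $W(f)$, at a representation of Plancherel mass one. Hence \eqref{Global} gives
\begin{align}
\label{Weyl}
\big(\mathrm{Tr}\,|W(f)|^q\big)^{1/q}\le B_p^{\,2d}\,\|f\|_p,\qquad1<p<2 .
\end{align}
This constant is the best possible. Indeed, $\mathrm{Tr}\,|W(f)|^{2m}$ is the integral \eqref{Moments} on $\RR^{2d}$ with an additional quadratic phase. This phase tends to $1$ when $f$ is concentrated at the origin, so the argument of Section 4.2 carries over.

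\section{The local constant}
A general Lie group need not have any nontrivial character. Near the identity, however, the exponentials $e^{iy\cdot x}$ almost preserve the norm, and \eqref{Localization} can be used on a sequence of scales with summable errors.

In this section $G$ is any unimodular Lie group of dimension $n$. A neighborhood of the identity is identified with a ball of $\RR^n$ through the exponential map, and the Haar measure is $J(x)\,dx$ with $J(0)=1$. The inverse of $x$ is $-x$ and the product is
\begin{align*}
x\circ x'=x+x'+r(x,x'),\qquad|r(x,x')|\le C|x||x'|,
\end{align*}
with $r$ smooth. The letter $C$ denotes constants that depend only on $p$, on $G$ and on the coordinates.

\subsection{Approximate characters}
Let $\delta\le\rho$ be sufficiently small. For $f\in C_c(U_\delta)$ and $y\in\RR^n$, one has
\begin{align}
\label{Characters}
\|\lambda(e^{iy\cdot x}f)\|_q\le e^{C(\rho^2|y|+\delta/\rho)}\,\|\lambda(f)\|_q .
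\end{align}
The proof uses the following standard fact. If $\alpha,\beta\in L^2(G)$ and $m(g)=\int\alpha(gb)\beta(b)\,db$, then
\begin{align}
\label{Multiplier}
\|\lambda(mf)\|_q\le\|\alpha\|_2\|\beta\|_2\|\lambda(f)\|_q .
\end{align}
For the exponent $2$ this holds because $|m|\le\|\alpha\|_2\|\beta\|_2$. For the exponent $\infty$ it holds because $m$ has norm at most $\|\alpha\|_2\|\beta\|_2$ in the Fourier algebra, whose dual is $VN(G)$ \cite{Eymard}. The exponent $q$ is reached by interpolation.

Let $x\in U_\delta$ and $b\in U_\rho$. Then $a=x\circ b$ lies in $U_{\rho+2\delta}\subset U_{3\rho}$, and $x=a-b+r(a,-b)$. On the set $|a|,|b|\le4$, the function $\rho^{-2}r(\rho a,-\rho b)$ and each of its derivatives are bounded uniformly in $\rho$. Multiply $e^{iy\cdot r(\rho a,-\rho b)}-1$ by a fixed smooth cutoff that is supported in this set and equals $1$ for $|a|,|b|\le3$. With $t=\rho^2|y|$, the product has $C^{2n+1}$ norm at most $Ct(1+t)^{2n}$. Its Fourier coefficients on a large cube of $\RR^{2n}$ are therefore absolutely summable, with a bound of the same form. It follows that
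\begin{align*}
e^{iy\cdot x}=\sum_jc_j\,\alpha_j(x\circ b)\,\beta_j(b),\qquad\sum_j|c_j|\le1+Ct(1+t)^{2n}\le e^{C't},
\end{align*}
for $x\in U_\delta$ and $b\in U_\rho$, where $|\alpha_j|$ and $|\beta_j|$ are the indicator functions of $U_{\rho+2\delta}$ and $U_\rho$. Average this identity over $b\in U_\rho$ with respect to the Haar measure and apply \eqref{Multiplier} to each term. The resulting factor is at most $e^{C't}(\mathrm{vol}\,U_{\rho+2\delta}/\mathrm{vol}\,U_\rho)^{1/2}$. The ratio of volumes is at most $1+C\delta/\rho$, which proves \eqref{Characters}.

\subsection{Passing from one scale to the next}
For small $\delta$, set
\begin{align*}
\rho=\delta^{5/6},\qquad\delta'=\delta^{4/3},\qquad\eta=\delta^{3/2}.
\end{align*}
Applying \eqref{Characters} to the function $e^{iy\cdot x}f$ and the vector $-y$ gives
\begin{align*}
\|\lambda(e^{iy\cdot x}f)\|_q\ge e^{-C\delta^{1/6}(1+\eta|y|)}\|\lambda(f)\|_q .
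\end{align*}
In \eqref{Localization} one has $\eta\,\EE|y|\le C$. By Jensen's inequality, the left-hand side of \eqref{Localization} is thus at least $e^{-C\delta^{1/6}}\|\lambda(f)\|_q$.

The Gaussian is now truncated. Fix a smooth function $0\le\zeta\le1$, supported in $|x|<1/2$ and equal to $1$ for $|x|\le1/4$, and let $w(x)=g_\eta(x)\zeta(x/\delta')$. Since $\delta'/\eta=\delta^{-1/6}$, one has on $\RR^n$
\begin{align}
\label{Window}
\|w\|_p\le1,\qquad\|g_\eta-w\|_p\le C\delta,\qquad|\pd w(x)|\le C\eta^{-1-n/p}e^{-|x|^2/(4\eta^2)},
\end{align}
where $\pd$ is the Euclidean gradient. For $f\in C_c^\infty(U_\delta)$, put $f^a(x)=f(x)w(x-a)$. The errors being estimated by \eqref{Kunze}, the inequality \eqref{Localization} yields
\begin{align}
\label{One-Step}
\|\lambda(f)\|_q\le\Big(\int_{\RR^n}\|\lambda(f^a)\|_q^p\,da\Big)^{1/p}+C\delta^{1/6}\|f\|_p .
\end{align}

Let $\nabla f$ be the gradient of $f$ in a fixed basis of left-invariant vector fields. For $\sigma>0$, define $A(\delta,\sigma)$ as the least $A\ge0$ such that
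\begin{align}
\label{A}
\|\lambda(f)\|_q\le A\|f\|_p+\sigma\|\nabla f\|_p\qquad\text{for all }f\in C_c^\infty(U_\delta).
\end{align}
The three norms in \eqref{A} are invariant under left translations. If $f^a\neq0$, then $|a|\le2\delta$. Since $|(-a)\circ x|\le2|x-a|$ near the origin, $f^a$ is then supported in the left translate $a\circ U_{\delta'}$. Moreover, \eqref{Window} implies
\begin{align*}
\Big(\int\|f^a\|_p^p\,da\Big)^{1/p}\le\|f\|_p,\qquad\Big(\int\|\nabla f^a\|_p^p\,da\Big)^{1/p}\le\|\nabla f\|_p+\frac C\eta\|f\|_p .
\end{align*}
Applying \eqref{A} at the scale $\delta'$ to each $f^a$ in \eqref{One-Step}, one finds
\begin{align}
\label{Recursion}
A(\delta,\sigma)\le A(\delta^{4/3},\sigma)+C\sigma\delta^{-3/2}+C\delta^{1/6}.
\end{align}

\subsection{The last scale}
The pieces $f^a$ can also be compared directly with multiples of a Gaussian. For the Lebesgue measure one has $\|f(\cdot+z)-f\|_p\le C|z|\|\nabla f\|_p$, and hence
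\begin{align*}
\Big(\int\|f^a-f(a)\,w(\cdot-a)\|_p^p\,da\Big)^{1/p}\le C_0\,\eta\,\|\nabla f\|_p
\end{align*}
for some constant $C_0$. For $|a|\le\delta$, the function $w(\cdot-a)$ has the left translate $x\mapsto w(x+r(a,x))$. As $|r(a,x)|\le C\delta|x|$, the last bound in \eqref{Window} shows that this translate differs from $w$ by at most $C\delta$ in $L^p(G)$. Also, $(\int|f(a)|^pda)^{1/p}\le(1+C\delta)\|f\|_p$. It then follows from \eqref{One-Step} and \eqref{Kunze} that
\begin{align*}
A(\delta,C_0\delta^{3/2})\le\|\lambda(w)\|_q+C\delta^{1/6}.
\end{align*}
As $\delta\to0$, the rescaled functions $\eta^{n/p}w(\eta x)$ tend to $g_1$ in $L^p(\RR^n)$. Approximating $g_1$ by a fixed function of compact support and using \eqref{Kunze} and \eqref{Contraction-1}, one sees that $\|\lambda(w)\|_q\to B_p^n$. Therefore
\begin{align}
\label{Base}
\limsup_{\delta\to0}A(\delta,C_0\delta^{3/2})\le B_p^{\,n}.
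\end{align}

\subsection{Iteration}
Fix a small $\delta$, and let $\delta_j=\delta^{(4/3)^j}$ and $\sigma_\ell=C_0\delta_\ell^{3/2}$. Using \eqref{Recursion} $\ell$ times gives
\begin{align*}
A(\delta,\sigma_\ell)\le A(\delta_\ell,\sigma_\ell)+C\sum_{j<\ell}(\delta_\ell/\delta_j)^{3/2}+C\sum_{j<\ell}\delta_j^{1/6}.
\end{align*}
The first sum is at most $\ell\,\delta_{\ell-1}^{1/2}$, which tends to $0$, and the second is at most $C\delta^{1/6}$. By \eqref{Base}, the upper limit of $A(\delta,\sigma_\ell)$ as $\ell\to\infty$ is at most $B_p^n+C\delta^{1/6}$. Since $\sigma_\ell\to0$, the gradient term in \eqref{A} disappears in the limit, and every $f\in C_c^\infty(U_\delta)$ satisfies
\begin{align*}
\|\lambda(f)\|_q\le\big(B_p^{\,n}+C\delta^{1/6}\big)\|f\|_p .
\end{align*}
Such functions are dense in $L^p(U_\delta)$, and the proof of \eqref{Local} is complete.

\section{Connection with the Dunkl transform}
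The inequality \eqref{Localization} also applies to matrix-valued functions. Combined with the rule \eqref{Coproduct}, it gives a sharp estimate for the Fourier transform attached to the parabose oscillator.

Let $D\ge1$ be an integer and $\mu=(D-1)/2$. Let $d\omega$ be the multiple of $|s|^{2\mu}ds$ on $\RR$ for which $e^{-\pi s^2}$ has integral one. The Dunkl transform is
\begin{align*}
\widetilde f(\xi)=\int_\RR f(s)\,E_\mu(-2\pi is\xi)\,d\omega(s),\qquad E_\mu(z)=\EE\,\big[(1+\theta_1)e^{z\theta_1}\big],
\end{align*}
where $\theta$ is uniformly distributed on the unit sphere of $\RR^D$. Its norm from $L^p(\omega)$ to $L^q(\omega)$ was studied for even $q$ in \cite{Bouzeffour}.

Let $S$ and $R$ be two anticommuting Pauli matrices. Iterating \eqref{Coproduct} as in Green's construction of parabosons \cite{Green}, define for $x\in\RR^D$
\begin{align*}
\underline x=x_1S^{(1)}R^{(2)}\cdots R^{(D)}+x_2S^{(2)}R^{(3)}\cdots R^{(D)}+\cdots+x_DS^{(D)}.
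\end{align*}
The terms anticommute, so this traceless matrix has the eigenvalues $\pm|x|$ with equal multiplicities. For $f\in C_c(\RR)$, let $\Psi(x)=f(\underline x)$. Integration in polar coordinates gives $\widehat\Psi(\xi)=\widetilde f(\underline\xi)$.

Take for $\cM$ the bounded matrix-valued functions on $\RR^D$, with the integral of the normalized trace, and let $\Lambda(m)=\widehat{m\Psi}$. The left-hand side of \eqref{Localization} equals $\|\widehat\Psi\|_q$. On the right-hand side, $\Psi\,g_\eta(\cdot-a)$ may be replaced by $\Psi(a)g_\eta(\cdot-a)$ in the limit $\eta\to0$, as in Section 5.1; the error is bounded entry by entry using \eqref{Beckner}. Hence $\|\widehat\Psi\|_q\le B_p^D(\int\|\Psi(a)\|_q^p\,da)^{1/p}$. With $[f]_r(s)=\big(\frac12|f(s)|^r+\frac12|f(-s)|^r\big)^{1/r}$, this inequality and its dual read
\begin{align*}
\|\widetilde f\|_q\le B_p^{\,2\mu+1}\big\|[f]_q\big\|_p,\qquad\big\|[\widetilde f\,]_p\big\|_q\le B_p^{\,2\mu+1}\|f\|_p .
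\end{align*}
Thus, when $2\mu$ is an integer, $\|\widetilde f\|_q\le B_p^{2\mu+1}\|f\|_p$ holds for all $1<p<2$ as soon as $|f|$ or $|\widetilde f|$ is even. This includes every real-valued $f$, and there is equality for $e^{-\pi s^2}$.

\section{Conclusion}
The Hausdorff--Young constant has been found for all exponents on connected amenable unimodular Lie groups. This removes the restriction to even $q$ from the results of Klein and Russo on the Heisenberg group and the Weyl transform. The local constant has been found on all unimodular Lie groups, compact and semisimple ones included, with no symmetry assumption on the functions. Both results come from the comparison \eqref{Key} between a plain sum and a sum twisted by a reflection, followed by a contraction.

Some related questions are not settled here. The trace was used throughout, so non-unimodular groups are not covered. For noncompact semisimple groups, the global constant is only bounded from below, by Section 4.2. Finally, the sharp inequality for the Dunkl transform has been obtained only for integer $2\mu$ and under a parity condition on the modulus; it would be desirable to lift both restrictions.

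\end{document}
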